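\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\IC}{IC}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}

\begin{document}
\title{The Jantzen conjecture for twisted Verma modules\\ and the unitary dual of complex quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
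We determine the Jantzen filtration of every twisted Verma module for a quantum group at a complex non-root of unity. The layers are semisimple, and their multiplicities are given by Kazhdan--Lusztig combinatorics. We also classify the irreducible unitary representations of all complex semisimple quantum groups in terms of the unitary duals of complex reductive groups.
\end{abstract}

\section{Introduction}

Jantzen filtrations of twisted Verma modules go back to Andersen and Lauritzen \cite{AL}. Andersen \cite{An} carried them over to quantum groups, and Pedersen \cite{Pe} defined them for arbitrary highest weights and proved a sum formula. A sum formula does not determine the individual layers. For ordinary Verma modules over a Lie algebra the layers are described by the Jantzen conjecture, which was proved by Beilinson and Bernstein \cite{BB}, and later by other methods in \cite{So2,Ku,Wi}. We know of no such result for twisted Verma modules, even for Lie algebras.

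Our first goal is to prove it, see Theorem~\ref{thm:J}. For every weight $\lambda$ and every $w\in W$ the layers of the twisted Verma module $M^w(\lambda)$ are semisimple. Their multiplicities are the coefficients of the product of a standard basis element and a Kazhdan--Lusztig basis element. The positivity of such coefficients is due to Dyer and Lehrer \cite{DL}. As in \cite{So2,Ku,Wi} we reduce the problem to a Lefschetz property in equivariant cohomology. The untwisted case uses the theorem of Bernstein and Lunts \cite{BL} on attracting fixed points. We need a version for hyperbolic fixed points, see Lemma~\ref{lem:HL} and Proposition~\ref{prop:basis}. Fujita and Hernandez \cite{FH} study a related problem for tensor products, with a differently defined filtration.

Our second goal concerns the complex quantum group $G_q$, $0<q<1$, whose principal series are the Harish-Chandra counterparts of twisted Verma modules. Arano \cite{Ar} compared the unitary dual of $G_q$ with that of $G$ for parameters with small imaginary part. This settles $SL_q(n,\C)$, but leaves out parameters in the other types. In Theorem~\ref{thm:U} we obtain, in all types, a bijection
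\[
\widehat{G_q}\;\longleftrightarrow\;\coprod_{\tau}\ \widehat{G_\tau}^{\,\mathrm{real}} .
\]
Here $\tau$ runs over the conjugacy classes of the compact form of $G$, the group $G_\tau\subset G$ is the centralizer of $\tau$, and ``real'' means real infinitesimal character. The idea of letting $q$ vary while the rank of a Hermitian form stays constant is Arano's. We take a different limit, in which the imaginary part tends to infinity, so that centralizers which are not Levi subgroups appear. The theorem reduces the quantum problem to the classical one. For the latter there are explicit answers in many cases, e.g.\ \cite{Ba}, and an algorithm in general \cite{ALTV}.

Both results need a description of quantum category $\mathcal O$ for arbitrary weights. It is given in Section~\ref{sec:O} and is the quantum version of theorems of Soergel \cite{So1} and Fiebig \cite{Fi}. For integral weights and generic $q$ compare \cite{AM}.

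\subsection{Notation}

We mostly use the notation of \cite{Pe}. Thus $\mathfrak g$ is a complex semisimple Lie algebra with roots $\Phi\supset\Phi^+\supset\Pi$, Weyl group $W$, root lattice $Q$ and weight lattice $\Lambda$. We fix $q\in\C^*$, not a root of unity, and let $U_q$ be the quantum group. Put $q_\beta=q^{(\beta|\beta)/2}$ and $\Phi^+(w)=\Phi^+\cap w(-\Phi^+)$. A weight is a character of $U_q^0$, and $q^\eta$ is the weight $K_\alpha\mapsto q^{(\eta|\alpha)}$. We write $M(\lambda)$, $DM(\lambda)$ and $L(\lambda)$ for the Verma module, its dual and its simple quotient. The twisted Verma module is $M^w(\lambda)=T_wM(w^{-1}.\lambda)$, where $T_w$ is the twisting functor.

Let $\Phi_\lambda$ be the set of roots $\beta$ such that
\[
(q^\rho\lambda)(K_\beta)^2=q_\beta^{2n_\beta(\lambda)}\quad\text{for some }n_\beta(\lambda)\in\Z .
\]
This is a root system, with positive roots $\Phi_\lambda^+=\Phi_\lambda\cap\Phi^+$ and Weyl group $W_\lambda$. Put $\Phi^+(\lambda)=\{\beta\in\Phi_\lambda^+\mid n_\beta(\lambda)>0\}$. Since $q$ is not a root of unity, there is a unique $\bar\lambda\in\mathbb Q\Phi_\lambda$ with $\langle\bar\lambda,\beta^\vee\rangle=n_\beta(\lambda)$ for all $\beta\in\Phi_\lambda$. The set
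\[
\Omega=\{\lambda q^{\sigma\bar\lambda-\bar\lambda}\mid\sigma\in W_\lambda\}
\]
is identified with $W_\lambda\bar\lambda$ by $y\mapsto\bar y$. So $W_\lambda$ acts on $\Omega$, with $s_\beta y=yq^{-n_\beta(y)\beta}$. Let $\lambda_+$ and $\lambda_-$ be the largest and smallest elements of $\Omega$. Put $l(y)=\#\{\beta\in\Phi_\lambda^+\mid n_\beta(y)<0\}$.

The Hecke algebra of $W_\lambda$, with standard basis $H_\sigma$, acts on the free $\Z[v,v^{-1}]$-module with basis $M_y$, $y\in\Omega$. For a simple root $\beta$ of $\Phi^+_\lambda$ and $s=s_\beta$ the action is
\[
H_sM_y=\begin{cases}M_{sy}&n_\beta(y)>0,\\ v^{-1}M_y&n_\beta(y)=0,\\ M_{sy}+(v^{-1}-v)M_y&n_\beta(y)<0.\end{cases}
\]
Let $\underline M_x=\sum_yv^{l(x)-l(y)}P_{y,x}(v^{-2})M_y$ be its Kazhdan--Lusztig basis. For $w\in W$ let $u\in W_\lambda$ be the element with $\Phi_\lambda^+\cap u(-\Phi_\lambda^+)=\Phi_\lambda\cap\Phi^+(w)$. Define Laurent polynomials $m^w_{y,x}$ by
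\begin{equation}\label{eq:m}
H_{u^{-1}}\,\underline M_x=\sum_{y\in\Omega}m^w_{y,x}\,M_{u^{-1}y}.
\end{equation}

\section{Projective modules and moment graphs}\label{sec:O}

Let $S$ be the symmetric algebra of $Q\otimes\C$, with $Q$ in degree $2$. Let $R$ be its completion at the origin, with maximal ideal $\m$. We often use that a reflexive $R$-module is the intersection of its localizations at the primes of height one.

Let $\mathcal O_R$ be the category of $U_q\otimes R$-modules $M=\bigoplus_{y\le\lambda_+}M_y$ such that $K_\alpha$ acts on $M_y$ as $y(K_\alpha)e^\alpha$. It contains deformed Verma modules $\Delta(y)$ and dual Verma modules $\nabla(y)$. By \cite[Proposition 1.9]{DK}, the determinant of the Shapovalov map $\Delta(y)\to\nabla(y)$ in weight $yq^{-\eta}$ is a unit times
\begin{equation}\label{eq:det}
\prod_{\beta\in\Phi^+(y)}\beta^{\,\mathcal P(\eta-n_\beta(y)\beta)},
\end{equation}
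where $\mathcal P$ is Kostant's partition function. We regard $\Delta(y)$ as a submodule of $\nabla(y)$. Verma modules have finite length, and their composition factors are strongly linked to the highest weight \cite[Theorem 7.4]{Pe}.

The functor $M\mapsto M_x$ is represented by a module with a finite Verma flag. Since $R$ is complete, that module has a summand $P(x)$ which is a projective cover of $L(x)$. Being a summand of $M\mapsto M_x$, the functor $\Hom(P(x),-)$ is exact and commutes with base change. If the weight spaces of $M$ are free of finite rank, then $\Hom(P(x),M)$ is free of rank $[M/\m M:L(x)]$. For $x\in\Omega$ only the $\Delta(y)$ with $y\in\Omega$ and $y\ge x$ occur in a Verma flag of $P(x)$. Put $\V=\Hom(P(\lambda_-),-)$.

\begin{lemma}\label{lem:V}
For $y\in\Omega$ the module $\V\Delta(y)$ is free of rank one, and $\V$ kills no nonzero submodule of $M(y)$.
\end{lemma}
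\begin{proof}
Since $U_q^-$ is a domain, a nonzero submodule of $M(y)$ contains a Verma module. By finite length it contains a simple one, which is $M(\lambda_-)$ by \eqref{eq:det}. In both $M(y)$ and $M(\lambda_-)$, the weight spaces at height at most $k$ below $y$ have total dimension asymptotic to $ck^{|\Phi^+|}$, with the same $c>0$. Hence $[M(y):L(\lambda_-)]=1$.
\end{proof}

\begin{lemma}\label{lem:f}
Let $y\in\Omega$, $\beta\in\Phi^+(y)$ and $z=s_\beta y$. There is a homomorphism $f:\Delta(z)/\beta\to\Delta(y)/\beta$ such that $\V f$ is invertible. After localization at $(\beta)$, the module $\beta\nabla(y)$ is the preimage of $\operatorname{Im}f$ in $\Delta(y)$.
\end{lemma}
\begin{proof}
The determinant \eqref{eq:det} vanishes along $\beta$ to order one in weight $z$, and to order zero in higher weights. So the singular vectors of weight $z$ in $\Delta(y)/\beta$ form a reflexive module of rank one over the factorial ring $R/\beta$. This module is free, and a generator defines $f$.

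Let $\p$ be a prime of $R/\beta$ of height at most one. The generator is nonzero modulo $\p$. So $f$ is injective over the residue field of $\p$, and by exactness so is $\V f$. Thus $\V f$, a map between free modules of rank one, is given by an element lying in no such $\p$. This element is a unit.

Now localize at $(\beta)$. The image of $f$ misses the highest weight, so it dies in $\nabla(y)/\beta$. Its preimage in $\Delta(y)$ is therefore contained in $\beta\nabla(y)$. In weight $yq^{-\eta}$ both modules contain $\beta\Delta(y)$ with colength $\mathcal P(\eta-n_\beta(y)\beta)$, by \eqref{eq:det} and the injectivity of $f$. So they are equal.
\end{proof}

The moment graph has vertex set $\Omega$ and, for each $\beta\in\Phi^+(y)$, an edge $E$ with label $\beta$ joining $y$ to the smaller vertex $s_\beta y$. A sheaf $\F$ consists of modules $\F^y$ and $\F^E$, with a map $\F^y\to\F^E$ whenever $y$ is an end of $E$. Let
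\[
\partial_y:\F^y\to\bigoplus_E\F^E
\]
be the sum over the edges joining $y$ to smaller vertices, and put $\F_{[y]}=\ker\partial_y$. Number the vertices so that $y_i<y_j$ implies $i<j$. Let $\Gamma_j$ be the module of sections over $\{y_1,\dots,y_j\}$. The Braden--MacPherson sheaf $\B=\B(x)$ of \cite{BM}, completed to a sheaf over $R$, is characterized by the following properties.
\begin{enumerate}
\item $\B^y=0$ if $y$ comes before $x$, and $\B^x=R$.
\item $\B^E=\B^z/\beta$, where $z$ is the smaller end of $E$ and $\beta$ is its label.
\item If $y=y_j$ comes after $x$, then $\partial_y$ is a projective cover of the image of $\Gamma_{j-1}$ in $\bigoplus_E\B^E$.
\end{enumerate}

For $P=P(x)$ put
\[
A_y=\Hom(P,\Delta(y))\subset A'_y=\Hom(P,\nabla(y)).
\]
Define a sheaf $\F=\F(x)$ by $\F^y=\Hom_R(A_y,\V\Delta(y))$ and $\F^E=\F^z/\beta$. The map $\F^y\to\F^E$ sends $\xi$ to the map $\phi\mapsto(\V f)^{-1}\xi(f\phi)$, with $f$ as in Lemma~\ref{lem:f}. This construction is functorial in $P$. We fix generators of the $\V\Delta(y)$ and write $\F^y=A_y^*$.

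\begin{prop}\label{prop:BM}
We have $\F(x)\cong\B(x)$ and $\F(x)_{[y]}=(A'_y)^*$.
\end{prop}
\begin{proof}
Both $\F_{[y]}$ and $(A'_y)^*$ are reflexive submodules of $A_y^*$. Apply $\Hom(P,-)$ to the last statement of Lemma~\ref{lem:f}. This shows that they agree at $(\beta)$ for $\beta\in\Phi^+(y)$. At all other primes of height one both equal $A_y^*$. So they are equal.

Each $p\in\V P$ defines a section, with component $\phi\mapsto(\V\phi)(p)$ in $\F^y$. The map $\V P\to\F^y$ is surjective. Indeed, by Nakayama's lemma it suffices that $\V\phi\ne0$ for every nonzero $\phi:P\to M(y)$, and this follows from Lemma~\ref{lem:V}.

Let $P_j$ be the quotient of $P$ whose Verma flag consists of the factors $\Delta(y_i)$ with $i\le j$. The construction above gives maps $\V P_j\to\Gamma_j$. Put $y=y_j$. The kernel of $P_j\to P_{j-1}$ is canonically $(A'_y)^*\otimes\Delta(y)$, because $\operatorname{Ext}^1$ from a Verma module to a dual Verma module vanishes. So $\V$ of this kernel maps isomorphically onto $\F_{[y]}$, which is the kernel of $\Gamma_j\to\Gamma_{j-1}$. By induction $\V P_j\cong\Gamma_j$, and $\Gamma_j\to\Gamma_{j-1}$ is surjective. Since $\Gamma_j\to\F^y$ is also surjective, the image of $\partial_y$ equals the image of $\Gamma_{j-1}$.

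If $y\ne x$, then $\Hom(P,L(y))=0$, so $A_y\subset\m A'_y$. Dually $\F_{[y]}\subset\m\F^y$. This proves property 3, and the other two are clear.
\end{proof}

\section{Calculations with intersection cohomology}\label{sec:IC}

Cohomology has complex coefficients, and intersection complexes are normalized to be perverse. We write $H^\bullet_{\Gm}(\mathrm{pt})=\C[t]$.

\begin{lemma}\label{lem:HL}
Let $\Gm$ act linearly on $\A=\A^+\oplus\A^-$, with positive weights on $\A^+$ and negative weights on $\A^-$. Let $N\subset\A$ be a closed irreducible $\Gm$-stable subvariety of positive dimension. For $Z\subset\A$ closed and stable, let $H_Z$ be the equivariant cohomology of $\IC(N)$ with supports in $Z$.

Let $k\ge0$ and $a\in H_{\A^+}^{-k-1}$. If the image of $t^ka$ in $H_\A$ comes from $H_{\A^-}$, then $a=0$.
\end{lemma}
\begin{proof}
Put $N^\circ=N\setminus\A^-$. The stabilizers on $N^\circ$ are finite. The geometric quotient $Y=N^\circ/\Gm$ is projective over $Y_0=\operatorname{Spec}\C[N]^{\Gm}$. The map $\pi:Y\to Y_0$ is an isomorphism over $Y_0\setminus\{0\}$, and its fibre over $0$ is $Y'=(N^\circ\cap\A^+)/\Gm$. We have
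\[
H^d_{\Gm}(N^\circ,\IC(N))=H^{d+1}(Y,\IC(Y)),
\]
and likewise with supports \cite[\S9]{BL}. Here $t$ acts as a nonzero multiple of a $\pi$-ample class $\eta$. So $a$ restricts to a class $\bar a\in H^{-k}_{Y'}(Y,\IC(Y))$. By assumption $\eta^k\bar a$ vanishes in $H^k(Y,\IC(Y))$.

The decomposition theorem \cite[6.2.5]{BBD} gives
\[
\pi_*\IC(Y)=\mathcal K\oplus\bigoplus_j i_*V_j[-j],
\]
where $i$ is the inclusion of $0$ and the $V_j$ are vector spaces. Here $\mathcal K=\IC(Y_0)$ if $\dim Y_0>0$, and $\mathcal K=0$ otherwise. The complex $i^!\mathcal K$ lives in positive degrees and $i^*\mathcal K$ in negative degrees. Hence $H^{-k}_{Y'}(Y,\IC(Y))=V_{-k}$ and $H^k(Y',\IC(Y))=V_k$. The map
\[
V_{-k}\xrightarrow{\ \eta^k\ }H^k(Y,\IC(Y))\longrightarrow V_k
\]
is the isomorphism of the relative hard Lefschetz theorem \cite[6.2.10]{BBD}, or the identity if $k=0$. Thus $\bar a=0$.

It follows that $a$ comes from $H_{\{0\}}^{-k-1}$. This group is zero, because the costalk of $\IC(N)$ at a point lives in positive degrees.
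\end{proof}

Let $G'\supset B'\supset T'$ be the adjoint group with root system $\Phi_\lambda$, its positive Borel subgroup and its maximal torus. Consider the partial flag variety with fixed point set $\Omega$ whose tangent weights at $y$ are the $\beta\in\Phi_\lambda$ with $n_\beta(y)<0$. Its moment graph is the one in Section~\ref{sec:O}. The cell $C_y=B'y$ has dimension $l(y)$.

Fix $x,y\in\Omega$. The opposite cell $\A$ through $y$ is $T'$-equivariantly a vector space with weights $-\beta$, $\beta\in\Phi^+(y)$. Put $N=\A\cap\overline{C_x}$ and $\I=\IC(N)$. Let $\bH_Z$ be the $T'$-equivariant cohomology of $\I$ with supports in $Z$, with scalars extended to $S$. By \cite[\S\S1 and 3]{BM}, the modules $\bH_{\{0\}}$ and $\bH_\A$ are free, and
\begin{equation}\label{eq:stalk}
\bigl(\B(x)_{[y]}\subset\B(x)^y\bigr)\cong\bigl(\bH_{\{0\}}\otimes_SR\subset\bH_\A\otimes_SR\bigr).
\end{equation}
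The sheaf $\B(x)$ is the completion of a graded sheaf, and \eqref{eq:stalk} respects the gradings up to a shift depending only on $y$. The generators of $\bH_\A$ have degree $\le0$, and those of $\bH_{\{0\}}$ have degree $\ge0$. Both inequalities are strict if $x\ne y$. The rank of $\bH_\A$ is $P_{y,x}(1)$, so Proposition~\ref{prop:BM} gives the following.

\begin{cor}\label{cor:KL}
For all $x,y\in\Omega$ we have $[M(y):L(x)]=P_{y,x}(1)$.
\end{cor}

Now fix $w\in W$ and a strictly dominant $\gamma\in\Hom(Q,\Z)$. Let $\A^-\subset\A$ be the span of the weights $-\beta$ with $\beta\in\Phi^+(w)$, and let $\A^+$ be the span of the others. The cocharacter $-w\gamma$ acts on $\A^+\oplus\A^-$ as in Lemma~\ref{lem:HL}. Let $h_d$ be the dimension of the non-equivariant group $H^d_{\A^+}(\A,\I)$.

\begin{lemma}\label{lem:count}
We have $\dim H^d_{\A^-}(\A,\I)=h_{-d}$, and $h_d=0$ unless $d\equiv l(x)-l(y)\bmod2$. Moreover
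\[
\sum_dh_dv^{-d}=v^c\,m^w_{y,x},\qquad c=\#\{\beta\in\Phi_\lambda\cap\Phi^+(w)\mid n_\beta(y)=0\}.
\]
\end{lemma}
\begin{proof}
By Braden's theorems \cite[Theorems 1 and 8]{Br}, $H^\bullet_{\A^+}(\A,\I)\cong H^\bullet_c(\A^-,\I)$, and this cohomology is pure. Verdier duality gives the first claim. For the others we count points over a finite field with $v^{-2}$ elements.

Let $g$ be the function on the flag variety with value $P_{z,x}(v^{-2})$ on $C_z$. Identify $M_z$ with $v^{l(z)}$ times the characteristic function of $C_z$, so that $\underline M_x=v^{l(x)}g$. Then $v^{-l(u)}H_{u^{-1}}$ is convolution with $B'u^{-1}B'$. Put $y'=u^{-1}y$ and sum $H_{u^{-1}}g$ over the $B'$-stable set $C_{y'}$. By \eqref{eq:m} this gives
\[
\sum_{p\in uC_{y'}}g(p)=v^{l(u)-l(y')-l(x)}\,m^w_{y,x}.
\]

Let $a$ and $b$ be the numbers of $\beta\in\Phi_\lambda^+$ with $n_\beta(y)<0$ that lie outside and inside $\Phi^+(w)$ respectively. Put $n=\dim\A^-$. The cell $uC_{y'}$ is the product of $\A^-$ with an $a$-dimensional unipotent subgroup of $B'$. We have
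\[
l(y)=a+b,\qquad l(y')=a+n,\qquad l(u)=b+c+n.
\]
Therefore $\sum_{p\in\A^-}g(p)=v^{c+l(y)-l(x)}m^w_{y,x}$.

This number is a polynomial in the size of the field, and it is the Frobenius trace on $H_c^\bullet(\A^-,\I[l(y)-l(x)])$. By purity this cohomology is even, and its Betti numbers are the coefficients of the polynomial.
\end{proof}

Put $\bH^\pm=\bH_{\A^\pm}$. By parity these modules are free over $S$ and commute with restriction to subtori. By the localization theorem we have $\bH_{\{0\}}\subset\bH^+\subset\bH_\A$. The first quotient is killed by a power of the product of the weights of $\A^+$. The second is killed by a power of the product of the weights of $\A^-$. So for a prime $\p\subset R$ of height one,
\begin{equation}\label{eq:loc}
\bH^+\otimes_SR_\p=\begin{cases}\bH_{\{0\}}\otimes_SR_\p&\text{if }\p=(\beta),\ \beta\in\Phi^+(y)\cap\Phi^+(w),\\ \bH_\A\otimes_SR_\p&\text{otherwise.}\end{cases}
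\end{equation}
The same holds for $\bH^-$, with $ww_0$ in place of $w$. Let $H^\pm\subset H$ be the specializations of $\bH^\pm\subset\bH_\A$ along $\beta\mapsto\langle\beta,w\gamma\rangle t$. Up to the sign of $t$, they are the $\Gm$-equivariant groups of Lemma~\ref{lem:HL}.

\begin{prop}\label{prop:basis}
The $\C[t]$-module $H^+$ has a homogeneous basis $(e_i)$, with $h_d$ elements in degree $d$, such that the elements $t^{-\deg e_i}e_i$ form a basis of $H^-$.
\end{prop}
\begin{proof}
This is clear if $N$ is empty or a point. Otherwise put $E=H/(t-1)H$. Since $H$ is free, each of its homogeneous components embeds in $E$. For $d\equiv l(x)-l(y)\bmod 2$, let $F^\pm_d\subset E$ be the image of the degree $d$ part of $H^\pm$. By Lemma~\ref{lem:count},
\[
\dim F^+_d=\sum_{d'\le d}h_{d'},\qquad\dim F^-_{-d-2}=\sum_{d'>d}h_{d'}.
\]
If $d\le-1$, then Lemma~\ref{lem:HL} with $k=-d-1$ gives $F^+_d\cap F^-_{-d-2}=0$. If $d\ge0$, the same follows by inverting the action of $\Gm$.

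So the two filtrations are opposite, and $E=\bigoplus_dF^+_d\cap F^-_{-d}$. Choose a basis of each summand. Its lifts to degree $d$ in $H^+$ are the $e_i$, and its lifts to degree $-d$ in $H^-$ are the $t^{-d}e_i$.
\end{proof}

\section{Jantzen filtration}

Twisting functors are defined over $R$ and commute with base change. We obtain modules $M^w_R(\lambda)\in\mathcal O_R$ with free weight spaces and the same character as $\Delta(\lambda)$. Moreover $M_R^{e}(\lambda)=\Delta(\lambda)$ and $M^{w_0}_R(\lambda)=\nabla(\lambda)$ \cite[Proposition 3.7 and Theorem 4.6]{Pe}.

Suppose $\alpha\in\Pi$ and $\beta=w(\alpha)>0$. The proofs of \cite[Propositions 6.1 and 6.2]{Pe} give a homomorphism $M^w_R(\lambda)\to M_R^{ws_\alpha}(\lambda)$. It is obtained by inducing and twisting a diagonal map in rank one, whose entries are, up to units,
\[
\prod_{j=1}^k\bigl((q^\rho\lambda)(K_\beta)^2e^{2\beta}-q_\beta^{2j}\bigr),\qquad k\ge0.
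\]
So it is an isomorphism if $\beta\notin\Phi^+(\lambda)$. In any case it becomes one after inverting $\beta$. We regard $M_R^w(\lambda)$ as a lattice in the simple module $\Delta(\lambda)\otimes\operatorname{Frac}R$, with the same highest weight space as $\Delta(\lambda)$.

\begin{lemma}\label{lem:tw}
Let $\p\subset R$ have height one. If $\p=(\beta)$ with $\beta\in\Phi^+(\lambda)\cap\Phi^+(w)$, then $M_R^w(\lambda)_\p=\nabla(\lambda)_\p$. Otherwise $M_R^w(\lambda)_\p=\Delta(\lambda)_\p$.
\end{lemma}
\begin{proof}
A reduced expression of $w_0$ beginning with one of $w$ gives a chain
\[
\Delta(\lambda)\to\dots\to M_R^w(\lambda)\to\dots\to\nabla(\lambda).
\]
It has one map for each positive root, and the roots in $\Phi^+(w)$ come before $M_R^w(\lambda)$. At $\p$ all these maps are isomorphisms, except for the map attached to $\beta$ when $\p=(\beta)$ and $\beta\in\Phi^+(\lambda)$. Isomorphic lattices with the same highest weight space are equal.
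\end{proof}

Let $B=\C[[t]]$, and define $R\to B$ by $\beta\mapsto\langle\beta,w\gamma\rangle t$. Thus $M_R^w(\lambda)\otimes_RB$ is the twist by $T_w$ of a Verma module deformed in the dominant direction $\gamma$. No root maps to zero. Hence
\[
M_B^w=M^w_R(\lambda)\otimes_RB\quad\text{and}\quad M_B^{ww_0}=M^{ww_0}_R(\lambda)\otimes_RB
\]
are lattices in the same simple module over $\C((t))$.

\begin{defn}
Put $n=|\Phi^+(\lambda)\cap\Phi^+(w)|$. The term $M^w(\lambda)^i$ of the Jantzen filtration is the image of $M_B^w\cap t^{i-n}M_B^{ww_0}$ in $M_B^w/tM_B^w=M^w(\lambda)$.
\end{defn}

This is the filtration of \cite[Theorem 6.3]{Pe} for our deformation. Indeed, the map $\Psi_B^w(\lambda)$ used there is a scalar, and on the highest weight space it is $t^n$ times a unit.

\begin{thm}\label{thm:J}
Let $q\in\C^*$ be a non-root of unity, let $\lambda$ be any weight and let $w\in W$. The Jantzen filtration of $M^w(\lambda)$ does not depend on $\gamma$, and its layers are semisimple. For $x\in\Omega$ we have
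\[
\sum_i\bigl[M^w(\lambda)^i/M^w(\lambda)^{i+1}:L(x)\bigr]\,v^i=v^{e}\,m^w_{\lambda,x},
\]
where $e=\#\{\beta\in\Phi_\lambda\cap\Phi^+(w)\mid n_\beta(\lambda)\ge0\}$.
\end{thm}
\begin{proof}
Use Section~\ref{sec:IC} with $y=\lambda$, and put $A^w=\Hom(P(x),M_R^w(\lambda))$. By Lemma~\ref{lem:tw}, Proposition~\ref{prop:BM}, \eqref{eq:stalk} and \eqref{eq:loc}, the lattices $(A^w)^*$ and $\bH^+\otimes_SR$ agree at every prime of height one. Both are free, so they are equal. In the same way $(A^{ww_0})^*=\bH^-\otimes_SR$.

Specialize to $B$ and dualize the basis of Proposition~\ref{prop:basis}. We obtain a basis $(e_j^*)$ of $\Hom(P(x),M_B^w)$ such that the $t^{\deg e_j}e_j^*$ form a basis of $\Hom(P(x),M_B^{ww_0})$. The functor $\Hom(P(x),-)$ is exact. Therefore
\begin{equation}\label{eq:deg}
\Hom(P(x),M^w(\lambda)^i)=\operatorname{span}\{e_j^*\mid n-\deg e_j\ge i\}
\end{equation}
inside $\Hom(P(x),M^w(\lambda))=(\bH^+\otimes_S\C)^*$. Since $e=n+c$, Lemma~\ref{lem:count} gives the multiplicity formula. The right hand side of \eqref{eq:deg} depends only on the grading of $\bH^+$, so the filtration does not depend on $\gamma$.

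To prove that the layers are semisimple, it suffices to show that every non-invertible $\phi:P(x')\to P(x)$ maps $\Hom(P(x),M^w(\lambda)^i)$ into $\Hom(P(x'),M^w(\lambda)^{i+1})$. The induced morphism $\B(x')\to\B(x)$ is a series of homogeneous morphisms $\phi_d$. By \eqref{eq:loc} each $\phi_d$ respects the lattices $\bH^+$. In view of \eqref{eq:deg} it is enough to prove that $\phi_d=0$ for $d\le0$.

Suppose $\phi_d\ne0$, and let $z$ be the first vertex at which it is nonzero. Then $\phi_d$ maps $\B(x')^z$ into $\B(x)_{[z]}$. The degree bounds after \eqref{eq:stalk} give $d\ge0$, with equality only if $x=x'=z$. In that last case $\phi$ acts invertibly on $\Hom(P(x),\Delta(x))$, so $\phi$ is invertible. This is a contradiction.
\end{proof}

\begin{remark}
The proof applies equally to the twisted Verma modules of \cite{AL} for $U(\mathfrak g)$. One replaces \eqref{eq:det} by Shapovalov's determinant and labels the edges by coroots. In both settings we use that the direction of the deformation lies in the chamber determined by $w$.
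\end{remark}

\section{Unitary representations}

From now on $0<q<1$. Let $G$ be the simply connected group of $\mathfrak g$, with compact form $G^c$ and maximal torus $T=\Hom(\Lambda,\C^*)$. The complex quantum group $G_q$ is the Drinfeld double of the compact quantum group $G^c_q$. We let $V$ run over the irreducible representations of $G_q^c$, with their invariant inner products.

We use three facts from \cite[Chapter 6]{VY}, which builds on \cite{JL}.

\smallskip\noindent\textbf{(a) Classification.} For $(\mu,\nu)\in\Lambda\times T$ there is a principal series module $I(\mu,\nu)=\bigoplus_VV^*\otimes V_\mu$. We call $V_\mu$ the multiplicity space of type $V$. The type with extremal weight $\mu$ is called minimal. It occurs once, in an irreducible subquotient $J(\mu,\nu)$.

The $J(\mu,\nu)$ are all the irreducible admissible modules. Two of them are isomorphic exactly when their parameters are $W$-conjugate. The unitary dual $\widehat{G_q}$ consists of those with a positive definite invariant form. The Hermitian dual of $I(\mu,\nu)$ is $I(\mu,\bar\nu^{-1})$, through a pairing that is given on each multiplicity space by the inner product of $V_\mu$.

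\smallskip\noindent\textbf{(b) Relation with category $\mathcal O$.} Choose $l,r\in T$ with $l=rq^\mu$ and $lr=\nu^{-1}q^{-2\rho}$. Let $F_l(M)$ be the locally finite part of $\Hom_\C(M(l),M)$ for the adjoint action. Then $I(\mu,\nu)\cong F_l(DM(r))$.

Suppose that $n_\beta(l)\ge0$ for all $\beta\in\Phi_l^+$. Then $F_l$ is exact on $\mathcal O$, and every submodule of $F_l(M)$ has the form $F_l(M')$ with $M'\subset M$. This is the quantum Bernstein--Gelfand theorem.

\smallskip\noindent\textbf{(c) Intertwining operators.} Let $\alpha\in\Pi$ and $m=\langle\mu,\alpha^\vee\rangle/2$. In an irreducible $U_q(\mathfrak{sl}_2)_\alpha$-summand of $V$ of spin $j$, choose an orthonormal weight basis $e^j_a$ such that $F_\alpha e^j_a$ is a positive multiple of $e^j_{a-1}$ for $a>-j$. The formula
\begin{equation}\label{eq:int}
e^j_m\longmapsto\prod_{k=|m|+1}^j\frac{q_\alpha^{2k}-\nu(\alpha)}{q_\alpha^{2k}\nu(\alpha)-1}\;e^j_{-m}
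\end{equation}
defines an intertwiner $I(\mu,\nu)\to I(s_\alpha\mu,s_\alpha\nu)$ whenever no denominator vanishes. Here $k$ increases in steps of one.

\smallskip
Write $\nu=\tau q^\xi$ with $\tau\in T\cap G^c$ and $\xi\in\Lambda\otimes\mathbb R$. The centralizer $G_\tau$ of $\tau$ in $G$ is connected and reductive, with roots $\Phi_\tau=\{\beta\mid\tau(\beta)=1\}$. Its Weyl group $W_\tau$ is the full stabilizer of $\tau$ in $W$ \cite{St}. We use the positive roots $\Phi_\tau\cap\Phi^+$ and the compact form $G^c_\tau=G_\tau\cap G^c$.

Facts (a)--(c) have classical versions for the complex group $G_\tau$ \cite{Du,BG}. We denote the modules by $I_\tau(\mu,\xi)$ and $J_\tau(\mu,\xi)$. In (a) the Hermitian dual has parameter $(\mu,-\xi)$. In (b) the $\rho$-shifted highest weights are
\[
a=(\mu-\xi)/2,\qquad b=(-\mu-\xi)/2 .
\]
In (c) the fraction is $(k-z)/(k+z)$ with $z=\langle\xi,\alpha^\vee\rangle/2$.

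Since $(q^\rho l)^2=\tau^{-1}q^{2a}$ and $(q^\rho r)^2=\tau^{-1}q^{2b}$, we have
\begin{gather*}
\Phi_l=\Phi_r=\{\beta\in\Phi_\tau\mid\langle a,\beta^\vee\rangle\in\Z\},\\
n_\beta(l)=\langle a,\beta^\vee\rangle,\qquad n_\beta(r)=\langle b,\beta^\vee\rangle .
\end{gather*}
These are the integral data of the classical parameter for $G_\tau$, and they do not depend on $q$. After conjugating by $W_l\subset W_\tau$ we may assume that, for all $\beta\in\Phi_l^+$,
\begin{equation}\label{eq:dom}
n_\beta(l)\ge0,\qquad\text{and}\quad n_\beta(r)\le0\ \text{ if }n_\beta(l)=0 .
\end{equation}
We identify each $V$ with the representation of $G^c$ that has the same highest weight. We let $V'$ run over the irreducible representations of $G_\tau^c$.

\begin{lemma}\label{lem:types}
Assume \eqref{eq:dom}. Then $J(\mu,\nu)$ is the socle of $I(\mu,\nu)$, and $J_\tau(\mu,\xi)$ is the socle of $I_\tau(\mu,\xi)$. The multiplicities of types satisfy
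\[
[J(\mu,\nu):V]=\sum_{V'}[V:V']\,[J_\tau(\mu,\xi):V'] .
\]
\end{lemma}
\begin{proof}
Write $\ch L(r)=\sum_{b'\in W_rb}c_{b'}\ch M(rq^{b'-b})$. By Corollary~\ref{cor:KL} and the Kazhdan--Lusztig theorem for non-integral weights \cite{So1}, the corresponding simple module for the Lie algebra of $G_\tau$ has the same coefficients $c_{b'}$. By (b),
\[
[F_l(L(r)):V]=\sum_{b'}c_{b'}\dim V_{a-b'} .
\]
The same formula holds for $G_\tau$, with $V'$ in place of $V$.

If $b'\ne b$ and $c_{b'}\ne0$, then $b'$ is strongly linked to $b$. So $b-b'$ is a sum of roots in $\Phi_l^+$, at least one of which has $n_\beta(r)>0$. For this root $n_\beta(l)>0$ by \eqref{eq:dom}. Hence
\[
|a-b'|^2-|\mu|^2=2(a|b-b')>0,
\]
and $a-b'$ is not a weight of the minimal type. Thus $F_l(L(r))$ contains the minimal type.

Every nonzero submodule of $DM(r)$ contains $L(r)$. By (b), every nonzero submodule of $I(\mu,\nu)$ therefore contains $F_l(L(r))$. So $F_l(L(r))$ is the socle and equals $J(\mu,\nu)$. The same argument applies to $G_\tau$. The multiplicity formula follows from $\dim V_\eta=\sum_{V'}[V:V']\dim V'_\eta$.
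\end{proof}

By (a), the module $J(\mu,\nu)$ is Hermitian exactly when some $w\in W$ sends $(\mu,\tau q^{-\xi})$ to $(\mu,\tau q^\xi)$. Such a $w$ fixes $\tau$, so it lies in $W_\tau$. Hence $J(\mu,\nu)$ is Hermitian if and only if $J_\tau(\mu,\xi)$ is.

Assume that this holds, as well as \eqref{eq:dom}. Choose a reduced expression $w=s_{i_1}\cdots s_{i_p}$ in $W$, and put $\beta_h=s_{i_1}\cdots s_{i_{h-1}}(\alpha_{i_h})$. Composing the operators \eqref{eq:int} gives an intertwiner
\[
\mathcal A(q):I(\mu,\tau q^{-\xi})\to I(\mu,\tau q^\xi).
\]
In its $h$-th factor the number $\nu(\alpha)$ of \eqref{eq:int} is replaced by $\nu(\beta)^{-1}$, where $\beta=\beta_h$. A denominator can vanish only if $\tau(\beta)=1$ and $\langle\xi,\beta^\vee\rangle=2k$. But then $n_\beta(l)=\langle\mu,\beta^\vee\rangle/2-k$ is a negative integer, contrary to \eqref{eq:dom}. So $\mathcal A(q)$ is defined for all $0<q<1$.

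On the minimal type all products in \eqref{eq:int} are empty. We normalize $\mathcal A(q)$ to be the identity there. Let $\mathcal A_\tau:I_\tau(\mu,-\xi)\to I_\tau(\mu,\xi)$ be the classical intertwiner defined in the same way, using a reduced expression of $w$ in $W_\tau$.

\begin{lemma}\label{lem:limit}
Fix $V,\mu,\tau,\xi$. The operator $\mathcal A(q)$ on $V_\mu$ is continuous in $q$. For a suitable reduced expression in $W_\tau$, its limit as $q\to1$ is $\mathcal A_\tau$, acting on $V_\mu$ through the restriction of $V$ to $G^c_\tau$.
\end{lemma}
\begin{proof}
Apply the Gram--Schmidt process to a weight basis of Lusztig's form of $V$. This realizes $V$ on a fixed Hilbert space, with generators depending continuously on $q\in(0,1]$. The projections onto the components of spin $j$ for $\alpha$ are then continuous. So is the map $e^j_m\mapsto e^j_{-m}$, which is the unitary part of a power of $F_\alpha$ or $E_\alpha$. This proves continuity.

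Consider the factor attached to $\beta=\beta_h$, and put $z=-\langle\xi,\beta^\vee\rangle/2$. As $q\to1$, the fraction in \eqref{eq:int} tends to $-1$ if $\tau(\beta)\ne1$. It tends to $(k-z)/(k+z)$ if $\tau(\beta)=1$. At $q=1$, a suitable representative $\dot s_\alpha\in G^c$ of $s_\alpha$ sends $e^j_m$ to $(-1)^{j-m}e^j_{-m}$. Moving all these representatives to the right, we find that the limit of $\mathcal A(q)$ is a scalar multiple of
\[
p_{\beta_1}\cdots p_{\beta_p}\,\dot w .
\]
Here $\dot w\in G^c$ represents $w$, and $p_\beta=1$ if $\beta\notin\Phi_\tau$. If $\beta\in\Phi_\tau$, then $p_\beta$ acts on the part of $V_\mu$ of spin $j$ for $\beta$ by
\[
\prod_{k=|\langle\mu,\beta^\vee\rangle|/2+1}^{j}\frac{z-k}{z+k}.
\]

The sets $\{\beta_1,\dots,\beta_h\}\cap\Phi_\tau$ are inversion sets for $W_\tau$. They grow by at most one root at a time, and the last one is the inversion set of $w$. So they determine a reduced expression of $w$ in $W_\tau$. For this expression the same rearrangement writes $\mathcal A_\tau$ as a scalar multiple of the same product, possibly with another representative of $w$.

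Two representatives differ by an element of $T$, which acts on $V_\mu$ by a scalar depending only on $\mu$. So the two operators are proportional, by a factor independent of $V$. Both are the identity on the minimal type, hence they agree.
\end{proof}

\begin{thm}\label{thm:U}
Let $0<q<1$, $\mu\in\Lambda$, $\tau\in T\cap G^c$ and $\xi\in\Lambda\otimes\mathbb R$. The $G_q$-module $J(\mu,\tau q^\xi)$ is unitary if and only if the $G_\tau$-module $J_\tau(\mu,\xi)$ is unitary. This gives a bijection
\[
\widehat{G_q}\;\longleftrightarrow\;\coprod_{\tau\in(T\cap G^c)/W}\widehat{G_\tau}^{\,\mathrm{real}} .
\]
More precisely, suppose that the two modules are Hermitian, with forms normalized to be positive on the minimal types. Then their signatures on the multiplicity spaces satisfy
\[
\operatorname{sig}_VJ(\mu,\tau q^\xi)=\sum_{V'}[V:V']\operatorname{sig}_{V'}J_\tau(\mu,\xi).
\]
\end{thm}
\begin{proof}
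We may assume that both modules are Hermitian and that \eqref{eq:dom} holds. By Lemma~\ref{lem:types}, the target of $\mathcal A(q)$ has a simple socle, which contains the minimal type. Its source is the Hermitian dual of the target, so it is generated by the minimal type. Hence the image of $\mathcal A(q)$ is $J(\mu,\tau q^\xi)$.

The invariant form $\langle\mathcal A(q)\,\cdot\,,\cdot\,\rangle$ therefore descends to this irreducible module. It is positive on the minimal type, so by Schur's lemma it is the normalized invariant Hermitian form. The same statements hold for $\mathcal A_\tau$ and $J_\tau(\mu,\xi)$.

Fix $V$. By Lemma~\ref{lem:limit} we obtain a continuous family of Hermitian forms on $V_\mu$, indexed by $q\in(0,1]$. The form at $q=1$ is the orthogonal sum of $[V:V']$ copies of the classical form on $V'_\mu$, over all $V'$. By Lemma~\ref{lem:types} the rank is the same for all $q\in(0,1]$. So the signature is constant, which proves the formula.

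Every $V'$ occurs in some $V$. Thus one form is positive definite exactly when the other is. Finally, the $W$-orbits of triples $(\tau,\mu,\xi)$ correspond to pairs consisting of a $W$-orbit of $\tau$ and a $W_\tau$-orbit of $(\mu,\xi)$. This gives the bijection.
\end{proof}

\begin{remark}
In particular, the unitary parameters $(\mu,\tau,\xi)$ do not depend on $q$. In every simple type other than $A$ there are non-central $\tau$ with $G_\tau$ semisimple. The trivial representation of such a $G_\tau$ gives an irreducible unitary representation of $G_q$ with the same types as $L^2(G^c/G^c_\tau)$. For $G$ of type $G_2$ and $G_\tau=SL_3(\C)$, these are the types of the functions on the sphere $S^6$.
\end{remark}

\end{document}
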